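\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\ACL}{\operatorname{ACL}}
\newcommand{\acl}{\operatorname{acl}^{\rm eq}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}

\begin{document}

\title[Independence and strong cofinality]{Independence, strong cofinality and the small index property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For countable structures with an independence relation, we characterize when the automorphism group has uncountable strong cofinality, the small index property or automatic continuity. This extends a theorem of Malicki on rooted trees. It also shows that the random tournament has all three properties, and proves Lascar's conjecture on subgroups of small index for $\omega$-stable theories and for $\omega$-categorical simple theories.
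\end{abstract}

\maketitle

\section{Introduction}

This paper is about automorphism groups of countable structures, with the topology of pointwise convergence, and about three rigidity properties that such groups may have.

A group $G$ has \emph{uncountable strong cofinality} if every chain of sets $W_0\subseteq W_1\subseteq\ldots$ with union $G$ satisfies $W_m^k=G$ for some $m,k$. The notion goes back to Bergman \cite{Be}. A Polish group has the \emph{small index property} if all its subgroups of index less than $2^{\aleph_0}$ are open, and it has \emph{automatic continuity} if all its homomorphisms into Polish groups are continuous. The usual route to these properties, due to Hodges, Hodkinson, Lascar and Shelah \cite{HHLS} and to Kechris and Rosendal \cite{KR}, goes through \emph{ample generics}, that is, a comeagre diagonal conjugacy class in $G^n$ for each $n$.

For $X\subseteq M$, let $\ACL(X)$ be the union of the finite orbits of the pointwise stabilizer of $X$ in $\Aut(M)$. Malicki \cite{Ma1} proved the following for a countable rooted tree $T$ (which should be non-degenerate, see Section \ref{sSIP}). The group $\Aut(T)$ has uncountable strong cofinality iff $\ACL(\emptyset)$ is finite. It has an open subgroup with ample generics iff it has the small index property, iff $\ACL(X)$ is finite for all finite $X$. He later obtained related characterizations for isometry groups of ultrametric spaces \cite{Ma2,Ma3}. These proofs rest on wreath product decompositions or on amalgamation of partial automorphisms.

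We show that a single feature of trees accounts for the rigidity properties: their algebraically closed subsets carry an independence relation. By this we mean a relation obeying the basic rules of non-forking in simple theories; the axioms are listed in Section \ref{sNot}. We allow any closure operator $\cl$ in place of $\ACL$, and write $\Gal(X)$ for the group induced on $\cl(X)$ by the automorphisms fixing $X$ pointwise.

\begin{theorem}\label{Th1}
Let $M$ be a countable structure with a closure operator and an independence relation, and let $G=\Aut(M)$.
\begin{enumerate}
\item $G$ has uncountable strong cofinality iff $\Gal(\emptyset)$ does;
\item $G$ has the small index property iff $\Gal(X)$ does for every finite $X\subseteq M$;
\item $G$ has automatic continuity iff $\Gal(X)$ does for every finite $X\subseteq M$.
\end{enumerate}
In particular, $G$ has all three properties if closures of finite sets are finite.
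\end{theorem}

For a rooted tree, $\Gal(X)$ has any one of these properties only when it is finite, and we recover Malicki's theorem in Section \ref{sSIP}. Ample generics cannot be part of the general statement. Indeed, Theorem \ref{Th1} applies to the random poset, for which all diagonal conjugacy classes of pairs are meagre \cite{KP}.

In the last section we apply the theorem to the random tournament, to all ultrahomogeneous structures with a stationary independence relation, to countable saturated models of $\omega$-stable theories, and to $\omega$-categorical simple structures. We also compare these applications with earlier work, including Lupini's recent theorem that the random poset has the small index property.

The proof factors certain $G$-valued matrices, indexed by the Cantor set, into a bounded number of matrices that depend only on the row or only on the column. The idea of building a Cantor set of automorphisms and then counting cosets comes from \cite{HHLS}. Back-and-forth constructions guided by independence were used by Lascar \cite{La1} and by Tent and Ziegler \cite{TZ}. Expressing many permutations at once as words in few is in the spirit of Galvin \cite{Ga}.

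\section{Notation and basic facts}\label{sNot}

Throughout, $M$ is a countable structure, $G=\Aut(M)$, and $G_A$ is the pointwise stabilizer of $A\subseteq M$.

\medskip
\paragraph{\textbf{Closed sets}}
A \emph{closure operator} assigns to each finite $X\subseteq M$ a set $\cl(X)$, possibly infinite, with $X\subseteq\cl(X)\subseteq M$. We require that $\cl(gX)=g\cl(X)$ for $g\in G$, and that $\cl(Y)\subseteq\cl(X)$ for finite $Y\subseteq\cl(X)$. Examples are $\ACL(X)$, the substructure generated by $X$, and $X$ itself.

A set is \emph{closed} if it equals $\cl(X)$ for some finite $X$. For closed $A,B$ there is a least closed set containing both. We denote it by $AB$ or $A\vee B$. For finite $X$, the group $G_{\cl(X)}$ is closed and normal in $G_X$, and
\[ \Gal(X)=G_X/G_{\cl(X)} \]
is a Polish group in the quotient topology. A \emph{partial automorphism} is the restriction of an element of $G$ to a closed set.

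\medskip
\paragraph{\textbf{Independence}}
An \emph{independence relation} is a ternary relation $A\perp_C B$ on closed sets with the following properties.
\begin{enumerate}
\item[(I1)] If $A\perp_C B$ and $g\in G$, then $gA\perp_{gC}gB$.
\item[(I2)] If $A\perp_C B$, then $B\perp_C A$.
\item[(I3)] $A\perp_C BD$ iff $A\perp_C B$ and $A\perp_{CB}D$.
\item[(I4)] For all $A,B,C$ there is $g\in G_C$ with $gA\perp_C B$.
\item[(I5)] Suppose that $C\subseteq A\cap B\cap D$, $g\in G_C$, and
\[ A\perp_C B,\qquad D\perp_C A,\qquad gD\perp_C B. \]
Then there are $a\in G_A$ and $b\in G_B$ such that $a$ and $bg$ agree on $D$, and $aD\perp_C AB$.
\end{enumerate}
Axiom (I5) is the independence theorem of Kim and Pillay \cite{KiPi}, written in terms of automorphisms. We use (I1) and (I2) without comment.

A relation satisfying (I1)--(I4) is \emph{stationary} if, whenever $C\subseteq B\cap D$, $g\in G_C$, $D\perp_C B$ and $gD\perp_C B$, some element of $G_B$ agrees with $g$ on $D$. This is the notion of \cite{TZ}, and it implies (I5). Indeed, in the situation of (I5) choose $a\in G_A$ with $aD\perp_A B$. Then $aD\perp_C AB$ by (I3), and stationarity gives $b\in G_B$ agreeing with $ag^{-1}$ on $gD$.

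\begin{lemma}\label{leCalc}
The following hold for closed sets.
\begin{enumerate}
\item[(a)] If $B\subseteq C$, then $A\perp_C B$. If $A\perp_C B$, then $A'\perp_C B'$ for all $A'\subseteq AC$ and $B'\subseteq BC$, and $AD\perp_D BD$ whenever $C\subseteq D\subseteq BC$.
\item[(b)] If $C,E\subseteq A$, $A\perp_C B$ and $F\perp_E AB$, then $AF\perp_C B$.
\item[(c)] If $E_i\subseteq K$ and $F_i\perp_{E_i}KF_1\ldots F_{i-1}$ for all $i\leq n$, then $F_i\perp_{E_i}K\vee\bigvee_{k\neq i}F_k$ for all $i\leq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $B\subseteq C$, take $g\in G_C$ with $gA\perp_C B$ and apply $g^{-1}$. Together with (I3), this shows that the base can be adjoined to either side of any independence. The remaining claims follow from the forward direction of (I3).

(b) By (a) we have $F\perp_A B$. Now apply (I3).

(c) Start with $KF_1\ldots F_{i-1}\perp_{E_i}F_i$, and use (b) to adjoin $F_{i+1},\ldots,F_n$ to the left side, in this order.
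\end{proof}

\paragraph{\textbf{Trees}}
Let $T$ be a countable rooted tree. A \emph{subtree} contains the root and is closed under predecessors. The \emph{type} of a vertex $t$ is the isomorphism type of its cone $T_t=\{s:s\geq t\}$. Two immediate successors of one vertex are \emph{twins} if they have the same type. This partitions the non-root vertices into \emph{twin classes}. Any two twins can be swapped by an automorphism supported on their cones.

\begin{proposition}\label{prTree}
Let $T$ be a countable rooted tree and $\cl=\ACL$. Then $AB=A\cup B$ for closed $A,B$, and every type-preserving isomorphism between closed sets extends to an automorphism. Moreover,
\[ A\perp_C B\iff A\cap B\subseteq C \]
defines a stationary independence relation.
\end{proposition}

\begin{proof}
Let $S$ be the subtree generated by a finite set $X$. Then $t\in\ACL(X)$ iff every $s\leq t$ outside $S$ has a finite twin class. Sufficiency follows by induction on height, and necessity by swapping twins outside $S$. Hence closed sets are subtrees, and the union of two closed sets is closed. Also, a closed set meets each infinite twin class in a finite set, and contains each finite twin class whose predecessor it contains.

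Let $f:A\to B$ be a type-preserving isomorphism of closed sets. By the above, for $t\in A$ there is a type-preserving bijection between the immediate successors of $t$ outside $A$ and those of $f(t)$ outside $B$. Matching their cones extends $f$ to $T$.

Axioms (I1)--(I3) are now clear. For (I4), the minimal vertices of $A\setminus C$ have infinite twin classes, so there are finitely many of them. Swap them with distinct twins outside $A\cup B\cup C$. For stationarity, extend the union of $g|_D$ and the identity on $B$.
\end{proof}

\section{Uncountable strong cofinality}\label{sCof}

In this section $M$ has a fixed closure operator and independence relation. We will approximate matrices of the form
\[ (\sigma,\tau)\mapsto x_6^\tau x_5^\sigma x_4^\tau x_3^\sigma x_2^\tau x_1^\sigma \]
by means of partial automorphisms.

Let $I$ be a finite non-empty set. For $\pi=(\sigma,\tau)\in I^2$ put $\pi_j=\sigma$ if $j$ is odd, and $\pi_j=\tau$ if $j$ is even. An \emph{$I$-system} consists of partial automorphisms $p_j^\sigma$ ($1\leq j\leq 6$, $\sigma\in I$) and closed sets $E_j^\pi$ ($0\leq j\leq 6$, $\pi\in I^2$) such that
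\[ E_{j-1}^\pi\subseteq\dom p_j^{\pi_j},\qquad p_j^{\pi_j}[E_{j-1}^\pi]=E_j^\pi. \]
Its \emph{value} at $\pi$ is the partial automorphism
\[ w^\pi=p_6^{\pi_6}\cdots p_1^{\pi_1}|_{E_0^\pi}. \]
For $1\leq j\leq 5$, the system is \emph{independent at $j$} if
\[ \ran p_j^{\pi_j}\perp_{E_j^\pi}\dom p_{j+1}^{\pi_{j+1}}\quad\text{for all }\pi\in I^2. \]
It is \emph{independent} if this holds for all $1\leq j\leq 5$. An \emph{extension} of a system is an $I$-system whose maps and sets contain the corresponding old ones.

Fix a system. An \emph{enlargement at level $j$} is a family $F_j=(F_j^\pi)_{\pi\in I^2}$ of closed sets with $F_j^\pi\supseteq E_j^\pi$. For $j\leq 5$ we call it
\begin{itemize}
\item \emph{constant}, if all the $F_j^\pi$ are equal to one set, which contains every $\dom p_{j+1}^\sigma$;
\item \emph{loose}, if $F_j^\pi\perp_{E_j^\pi}\dom p_{j+1}^{\pi_{j+1}}$ for all $\pi$;
\item \emph{free}, if for all $\pi$
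\[ F_j^\pi\perp_{E_j^\pi}\dom p_{j+1}^{\pi_{j+1}}\vee\bigvee\{F_j^\rho:\rho\neq\pi,\ \rho_{j+1}=\pi_{j+1}\}. \]
\end{itemize}
We will extend the system by choosing enlargements $F_0,\ldots,F_6$ and partial automorphisms $q_j^\sigma\supseteq p_j^\sigma$ such that
\begin{equation}\label{eqExt}
\dom q_j^\sigma=\dom p_j^\sigma\vee\bigvee_{\pi_j=\sigma}F_{j-1}^\pi,\qquad q_j^{\pi_j}[F_{j-1}^\pi]=F_j^\pi.
\end{equation}
Such an extension is independent at $j$ iff for all $\pi$
\begin{equation}\tag{$*_j$}
\ran p_j^{\pi_j}\vee\bigvee_{\rho_j=\pi_j}F_j^\rho\ \perp_{F_j^\pi}\ \dom p_{j+1}^{\pi_{j+1}}\vee\bigvee_{\rho_{j+1}=\pi_{j+1}}F_j^\rho .
\end{equation}

The first lemma moves an enlargement from one level to the next.

\begin{lemma}\label{lePush}
Suppose that a system is independent at $j$, and let $F_{j-1}$ be an enlargement at level $j-1$. Then there are partial automorphisms $q_j^\sigma\supseteq p_j^\sigma$ and an enlargement $F_j$ satisfying \eqref{eqExt} such that
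\begin{enumerate}
\item[(i)] $F_j$ is loose;
\item[(ii)] if $F_{j-1}$ is loose, then $F_j$ is free;
\item[(iii)] if $F_{j-1}$ is loose or constant, then $(*_j)$ holds.
\end{enumerate}
\end{lemma}

\begin{proof}
We index $\pi$ by $\sigma=\pi_j$ and $\tau=\pi_{j+1}$. Write $R^\sigma=\ran p_j^\sigma$, $D^\tau=\dom p_{j+1}^\tau$ and $E^{\sigma\tau}=E_j^\pi$. Let $K$ be the join of all the $R^\sigma$ and $D^\tau$.

Take the $\sigma\in I$ one after another. Extend $p_j^\sigma$ to the domain prescribed by \eqref{eqExt}. Then use (I4) to compose it with an element of $G_{R^\sigma}$, so that the range $Q^\sigma$ of the resulting map $q_j^\sigma$ is independent over $R^\sigma$ from the join of $K$ and the earlier ranges. Define $F^{\sigma\tau}=F_j^\pi\subseteq Q^\sigma$ by \eqref{eqExt}. By Lemma \ref{leCalc}(c),
\begin{equation}\label{eqA}
Q^\sigma\perp_{R^\sigma}K^\sigma,\quad\text{where } K^\sigma=K\vee\bigvee_{\sigma'\neq\sigma}Q^{\sigma'}.
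\end{equation}
Since $R^\sigma\perp_{E^{\sigma\tau}}D^\tau$, Lemma \ref{leCalc}(b) gives
\begin{equation}\label{eqB}
Q^\sigma\perp_{E^{\sigma\tau}}D^\tau ,
\end{equation}
and (i) follows.

Suppose that $F_{j-1}$ is loose. Applying $q_j^\sigma$ we get $F^{\sigma\tau}\perp_{E^{\sigma\tau}}R^\sigma$. So, by \eqref{eqA} and (I3),
\begin{equation}\label{eqC}
F^{\sigma\tau}\perp_{E^{\sigma\tau}}K^\sigma .
\end{equation}
This proves (ii), because $K^\sigma$ contains $D^\tau$ and all $F^{\sigma'\tau}$ with $\sigma'\neq\sigma$.

Next, adjoin the sets $F^{\sigma'\tau}$, $\sigma'\neq\sigma$, one at a time to the right side of \eqref{eqB}. This is allowed by Lemma \ref{leCalc}(b) and \eqref{eqC} for $\sigma'$, since $E^{\sigma'\tau}\subseteq D^\tau$ and both sides lie in $K^{\sigma'}$ just before $F^{\sigma'\tau}$ is adjoined. We obtain
\[ Q^\sigma\perp_{E^{\sigma\tau}}D^\tau\vee\bigvee_{\sigma'\neq\sigma}F^{\sigma'\tau}. \]
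As $E^{\sigma\tau}\subseteq F^{\sigma\tau}\subseteq Q^\sigma$, Lemma \ref{leCalc}(a) yields $(*_j)$.

Finally, if $F_{j-1}$ is constant, then $Q^\sigma=F^{\sigma\tau}$. So the left side of $(*_j)$ equals its base, and $(*_j)$ holds.
\end{proof}

The maps $(p_{7-j}^\sigma)^{-1}$ and the sets $E_{6-j}^{(\tau,\sigma)}$ form a system too, which we call the \emph{reverse} system. Applied to it, Lemma \ref{lePush} moves enlargements downwards. In that direction the words constant, loose and free at level $j$ refer to the ranges of the maps $p_j^\sigma$.

\begin{lemma}\label{leGrow}
Let $0\leq v\leq 6$, and let $B$ be closed. A system that is independent at every $j\neq v$ has an independent extension in which all the sets at level $v$ contain $B$.
\end{lemma}

\begin{proof}
Let $N$ be a closed set containing $B$, all $\ran p_v^\sigma$ (if $v\geq1$) and all $\dom p_{v+1}^\sigma$ (if $v\leq 5$). Put $F_v^\pi=N$ for all $\pi$. Apply Lemma \ref{lePush} successively for $v<j\leq 5$. If $v\leq5$, finish by choosing any $q_6^\sigma\supseteq p_6^\sigma$ and $F_6$ satisfying \eqref{eqExt}.

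The enlargement $F_v$ is constant, and $F_j$ is loose for $v<j\leq5$. Hence $(*_j)$ holds for $v<j\leq 5$. Treat the levels below $v$ in the same way, using the reverse system. If $1\leq v\leq5$, then $(*_v)$ reads $N\perp_N N$, so it holds too.
\end{proof}

The next lemma is the heart of the construction. It says that the values of an independent system can be extended at will, for all $\pi$ at once.

\begin{lemma}\label{leMain}
Suppose that a system is independent, that $g^\pi\in G$ extends $w^\pi$ for each $\pi\in I^2$, and that $N$ is closed. Then the system has an independent extension whose value at each $\pi$ extends $g^\pi|_N$.
\end{lemma}

\begin{proof}
We may assume that $N$ contains all $\dom p_1^\sigma$. Put $F_0^\pi=N$ and $F_6^\pi=g^\pi N$.

Starting from $F_0$, two applications of Lemma \ref{lePush} give $q_1,F_1,q_2,F_2$ such that $(*_1)$ and $(*_2)$ hold and $F_2$ is free. Starting from $F_6$, two applications to the reverse system give $q_6,F_5,q_5,F_4$. In the reverse system $F_5$ is loose, so $F_4$ is free and $(*_4)$ holds. Thus, for $\pi=(\sigma,\tau)$,
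\begin{equation}\label{eqFree}
\begin{split}
F_2^\pi&\perp_{E_2^\pi}\dom p_3^\sigma\vee\bigvee_{\tau'\neq\tau}F_2^{(\sigma,\tau')},\\
F_4^\pi&\perp_{E_4^\pi}\ran p_4^\tau\vee\bigvee_{\sigma'\neq\sigma}F_4^{(\sigma',\tau)}.
\end{split}
\end{equation}
Choose $u^\pi,v^\pi\in G$ that agree on $N$ with $q_2^\tau q_1^\sigma$ and $(q_5^\sigma)^{-1}(q_6^\tau)^{-1}g^\pi$, respectively. Then $u^\pi N=F_2^\pi$ and $v^\pi N=F_4^\pi$. We will find $q_3,F_3,q_4$ satisfying \eqref{eqExt}, $(*_3)$ and
\begin{equation}\label{eqMeet}
q_3^\sigma u^\pi=(q_4^\tau)^{-1}v^\pi\quad\text{on }N.
\end{equation}

Let $K$ be the join of all $\ran p_3^\sigma$ and $\dom p_4^\tau$. We treat the pairs $\pi=(\sigma,\tau)$ one after another. When treating $\pi$, we adjoin $F_2^\pi$ to the domain of the current extension of $p_3^\sigma$, and $F_4^\pi$ to the domain of the current extension of $(p_4^\tau)^{-1}$. We will do this so that \eqref{eqMeet} holds for $\pi$, and so that the common image $F_3^\pi$ of these two sets is independent over $E_3^\pi$ from the join $K'$ of $K$ and the earlier sets $F_3^\rho$.

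\medskip
\emph{Claim.} At any stage of such a construction, and for any $\pi=(\sigma,\tau)$,
\[ \ran p_3^\sigma\vee\bigvee_{\tau'}F_3^{(\sigma,\tau')}\ \perp_{E_3^\pi}\ \dom p_4^\tau\vee\bigvee_{\sigma'\neq\sigma}F_3^{(\sigma',\tau)}, \]
where the joins range over the pairs already treated.

\medskip
Indeed, by Lemma \ref{leCalc}(c), each $F_3^\rho$ defined so far is independent over $E_3^\rho$ from the join of $K$ and all the others. Start with $\ran p_3^\sigma\perp_{E_3^\pi}\dom p_4^\tau$, and adjoin the displayed sets one at a time by Lemma \ref{leCalc}(b). This is possible because no pair occurs twice, $E_3^{(\sigma,\tau')}\subseteq\ran p_3^\sigma$, and $E_3^{(\sigma',\tau)}\subseteq\dom p_4^\tau$. The claim is proved.

Now let $\pi=(\sigma,\tau)$ be the next pair to be treated. Let $A$ and $B$ be the ranges of the current extensions of $p_3^\sigma$ and $(p_4^\tau)^{-1}$, and extend these two maps to $x,y\in G$, respectively. Put
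\[ C=E_3^\pi,\qquad D=xF_2^\pi,\qquad g=yv^\pi(xu^\pi)^{-1}. \]
Since $g^\pi$ extends $w^\pi$, the maps $xu^\pi$ and $yv^\pi$ agree on $E_0^\pi$, which they send onto $C$. Hence $g\in G_C$. We have $gD=yF_4^\pi$, so \eqref{eqFree} gives $D\perp_C A$ and $gD\perp_C B$. The claim gives $A\perp_C B$.

By (I5) there are $a\in G_A$ and $b\in G_B$ such that $a=bg$ on $D$ and $aD\perp_C AB$. By (I4) and (I3), after multiplying $a$ and $b$ on the left by the same element of $G_{AB}$, we may assume that $aD\perp_C K'$. Now $ax$ and $by$ extend the two current maps, and $axu^\pi=byv^\pi$ on $N$. Restrict $ax$ and $by$ to the required domains and put $F_3^\pi=aD$. This completes the step.

When all pairs have been treated, the claim and Lemma \ref{leCalc}(a) give $(*_3)$. So we have an extension that is independent at $1,2,3,4$. By \eqref{eqMeet}, its value at $\pi$ is $g^\pi|_N$. Lemma \ref{leGrow} with $v=5$ extends it to an independent system.
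\end{proof}

For distinct binary sequences $\sigma,\tau$ of the same length, let $\Delta(\sigma,\tau)$ be the length of their longest common initial segment.

\begin{proposition}\label{prFact}
Let $Z_0,Z_1,\ldots$ be subsets of $G$, each of which meets $G_A$ for every closed $A$. Then there are $g_n\in Z_n$ and functions $f_1,\ldots,f_{10}:2^\NN\to G$ such that for all distinct $\sigma,\tau\in2^\NN$
\[ g_{\Delta(\sigma,\tau)}=\prod_{k=1}^{10}\big(f_k(\sigma)^{-1}f_k(\tau)\big)^{(-1)^k}. \]
\end{proposition}

\begin{proof}
Fix closed sets $B_0\subseteq B_1\subseteq\ldots$ with union $M$. For binary sequences of equal length we write $c(\sigma,\tau)=g_{\Delta(\sigma,\tau)}$ if $\sigma\neq\tau$, and $c(\sigma,\sigma)=1$.

At the start of stage $n$ we have $g_0,\ldots,g_{n-1}$ and two independent $\{0,1\}^n$-systems $\mathcal S$ and $\tilde{\mathcal S}$, whose values $w^\pi$ and $\tilde w^\pi$ satisfy
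\begin{equation}\label{eqInv}
c(\pi)w^\pi\subseteq\tilde w^\pi\quad\text{for all }\pi.
\end{equation}
For $n=0$, let all the sets be $\cl(\emptyset)$ and all the maps be the identity on $\cl(\emptyset)$. Stage $n$ consists of the following steps.
\begin{enumerate}
\item[(a)] By Lemma \ref{leGrow} for $v=0,\ldots,6$, extend $\tilde{\mathcal S}$ so that all its sets contain $B_n$. This preserves \eqref{eqInv}.
\item[(b)] Apply Lemma \ref{leMain} to $\mathcal S$, with $g^\pi$ extending $c(\pi)^{-1}\tilde w^\pi$ and $N$ containing all $\dom\tilde w^\pi$. Now $\tilde w^\pi\subseteq c(\pi)w^\pi$.
\item[(c)] Repeat (a) and (b) with the two systems interchanged and $c(\pi)$ inverted. Now all the sets of $\mathcal S$ contain $B_n$ too, and \eqref{eqInv} holds again.
\item[(d)] Choose $g_n\in Z_n$ fixing every $\ran w^\pi$ pointwise.
\item[(e)] Turn both systems into $\{0,1\}^{n+1}$-systems by putting $p_j^{\sigma\varepsilon}=p_j^\sigma$ and $E_j^{(\sigma\varepsilon,\tau\delta)}=E_j^{(\sigma,\tau)}$ for $\varepsilon,\delta\in\{0,1\}$.
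\end{enumerate}
The new systems are independent, because independence is a condition on each $\pi$ separately. We have $c(\sigma\varepsilon,\tau\delta)=c(\sigma,\tau)$ unless $\sigma=\tau$ and $\varepsilon\neq\delta$, in which case $1$ is replaced by $g_n$. So \eqref{eqInv} persists by (d).

For $\sigma\in2^\NN$, let $x_j(\sigma)$ be the union over all stages $n$ of the maps $p_j^{\sigma|n}$ of $\mathcal S$. It is an increasing union of partial automorphisms, and its domain and range contain every $B_n$. Hence $x_j(\sigma)\in G$. Define $y_j(\sigma)$ from $\tilde{\mathcal S}$ in the same way. By \eqref{eqInv}, for all $\sigma,\tau\in2^\NN$,
\[ c(\sigma,\tau)\,x_6(\tau)x_5(\sigma)\cdots x_2(\tau)x_1(\sigma)=y_6(\tau)y_5(\sigma)\cdots y_2(\tau)y_1(\sigma). \]
Let $h_1,\ldots,h_{11}$ be the functions $y_6,\ldots,y_2,\ y_1x_1^{-1},\ x_2^{-1},\ldots,x_6^{-1}$, where products and inverses are pointwise. Then
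\[ c(\sigma,\tau)=h_1(\tau)h_2(\sigma)h_3(\tau)\cdots h_{10}(\sigma)h_{11}(\tau). \]
Put $f_k=(h_1\cdots h_k)^{-1}$. Then $f_0=1$, and $f_{11}=1$ because $c(\sigma,\sigma)=1$. Substituting $h_k=f_{k-1}f_k^{-1}$ gives the formula.
\end{proof}

All three parts of Theorem \ref{Th1} will follow from the next result, which is a strong form of the Steinhaus property of Rosendal and Solecki \cite{RS}.

\begin{theorem}\label{ThCover}
Let $W_0\subseteq W_1\subseteq\ldots$ be symmetric subsets of $G$. Suppose that $G$ is covered by fewer than $2^{\aleph_0}$ sets of the form $gW_m$, where $g\in G$ and $m\in\NN$. Then $G_A\subseteq W_m^{20}$ for some $m$ and some closed set $A$.
\end{theorem}

\begin{proof}
Otherwise Proposition \ref{prFact} applies to $Z_n=G\setminus W_n^{20}$. For $\sigma\in2^\NN$ and $k\leq10$, choose a member $a_kW_{m_k}$ of the cover containing $f_k(\sigma)$, and let $m=\max_k m_k$. Colour $\sigma$ by the ten pairs $(a_k,m_k)$ together with $\sigma|m$.

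There are fewer than $2^{\aleph_0}$ colours, so some $\sigma\neq\tau$ have the same colour. Then $n=\Delta(\sigma,\tau)\geq m$, and $f_k(\sigma)^{-1}f_k(\tau)\in W_m^2$ for all $k$. Hence $g_n\in W_m^{20}\subseteq W_n^{20}$, which contradicts $g_n\in Z_n$.
\end{proof}

It remains to pass from $G_A$ to $G_{\cl(\emptyset)}$. Arguments of the following kind are well known, see \cite{Ro}.

\begin{lemma}\label{leBdd}
Let $C=\cl(\emptyset)$ and let $A$ be closed. There is $f\in G_C$ such that $G_C=(G_AfG_Af^{-1}G_A)^2$.
\end{lemma}

\begin{proof}
Choose $f\in G_C$ with $fA\perp_C A$. The set $S=G_AfG_Af^{-1}G_A\subseteq G_C$ is symmetric. Suppose that $h\in G_C$ and $A\perp_C hA$. By (I5) with $B=hA$, $D=fA$ and $g=h$, there are $a\in G_A$ and $b\in hG_Ah^{-1}$ with $a^{-1}bh\in G_D=fG_Af^{-1}$. Hence $h\in S$.

Given any $g\in G_C$, choose $h\in G_C$ with $hA\perp_C A\vee gA$. Then both $h$ and $g^{-1}h$ lie in $S$, so $g\in S^2$.
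\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}(1)]
Uncountable strong cofinality passes to quotients. Conversely, suppose that $\Gal(\emptyset)=G/G_C$ has it, where $C=\cl(\emptyset)$. Let $W_0\subseteq W_1\subseteq\ldots$ have union $G$. Replacing $W_m$ by $W_m\cap W_m^{-1}$ and dropping initial terms, we may assume that each $W_m$ is symmetric and contains $1$. By Theorem \ref{ThCover} and Lemma \ref{leBdd}, $G_C\subseteq W_m^k$ for some $m,k$. The images of the sets $W_n$ exhaust $G/G_C$, so $G=W_n^lG_C$ for some $n\geq m$ and some $l$. Thus $G=W_n^{k+l}$.
\end{proof}

\section{The small index property and ample generics}\label{sSIP}

\begin{theorem}\label{ThSIP}
Let $M$ be a countable structure with a closure operator and an independence relation.
\begin{enumerate}
\item Every subgroup of $G$ of index less than $2^{\aleph_0}$ contains $G_{\cl(X)}$ for some finite $X$.
\item If $\phi:G\to L$ is a homomorphism into a separable topological group, and $U$ is a neighbourhood of $1$ in $L$, then $\phi[G_{\cl(X)}]\subseteq U$ for some finite $X$.
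\end{enumerate}
\end{theorem}

\begin{proof}
For (1), apply Theorem \ref{ThCover} with every $W_m$ equal to the subgroup.

For (2), choose a symmetric open $V\ni1$ with $V^{40}\subseteq U$, and put $W=\phi^{-1}[V^2]$. Countably many translates $lV$ cover $L$, and $\phi^{-1}[lV]\subseteq gW$ for any $g\in\phi^{-1}[lV]$. So Theorem \ref{ThCover} applies with $W_m=W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}(2) and (3)]
The small index property passes from $G$ to the open subgroup $G_X$, which has countable index, and then to $\Gal(X)$. Conversely, suppose that all $\Gal(X)$ have it, and let $H\leq G$ have index less than $2^{\aleph_0}$. By Theorem \ref{ThSIP}, $H\supseteq G_{\cl(X)}$ for some $X$. Then $H\cap G_X$ is the preimage of a subgroup of small index in $\Gal(X)$, so $H$ is open.

Suppose that $G$ has automatic continuity, and let $\psi:G_X\to L$ be a homomorphism into a Polish group. Choose left coset representatives $t_i$, $i\in J=G/G_X$, one of which is $1$. The action of $g\in G$ on $J$ and the elements $\psi(t_{gi}^{-1}gt_i)$, $i\in J$, define a homomorphism from $G$ into the Polish group $\Sym(J)\ltimes L^J$. It is continuous, and $\psi$ is one of its coordinates restricted to $G_X$. So $G_X$ has automatic continuity, and hence so does $\Gal(X)$.

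Conversely, suppose that all $\Gal(X)$ have automatic continuity. Let $\phi:G\to L$ be a homomorphism into a Polish group, and let $U$ be a closed neighbourhood of $1$ in $L$. Take $X$ as in Theorem \ref{ThSIP}(2). Let $K$ and $N$ be the closures of $\phi[G_X]$ and $\phi[G_{\cl(X)}]$. Then $N\subseteq U$, the group $N$ is normal in $K$, and the induced homomorphism $\Gal(X)\to K/N$ is continuous. Hence $\phi$ maps a neighbourhood of $1$ into $(U\cap K)N\subseteq U^2$. As $U$ was arbitrary, $\phi$ is continuous.
\end{proof}

We now return to trees, with $\cl=\ACL$. The use of signs in the next lemma is taken from \cite{Ma1}.

\begin{lemma}\label{leSign}
Let $T$ be a countable rooted tree and let $X\subseteq T$ be finite. If $\Gal(X)$ is infinite, then it has none of the three properties in Theorem \ref{Th1}.
\end{lemma}

\begin{proof}
By Proposition \ref{prTree} and the open mapping theorem, $\Gal(X)$ is the compact group of all type-preserving automorphisms of $\ACL(X)$ that fix $X$ pointwise. Call one of its orbits \emph{branching} if it contains two distinct twins. A minimal vertex moved by an automorphism is sent to a twin. So $\Gal(X)$ acts faithfully on the union of the branching orbits, and there must be infinitely many of them.

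Each branching orbit gives a continuous sign character. Among finitely many such orbits, pick one of maximal height and swap two twins in it. The swap is odd on that orbit and trivial on the others. Hence the characters are linearly independent, and by compactness they map $\Gal(X)$ onto $(\ZZ_2)^\NN$. This map is continuous and open.

The group $(\ZZ_2)^\NN$ is an infinite-dimensional vector space, so it is the union of a countable chain of proper subgroups. It also has a non-open subgroup of index $2$, given by a non-principal ultrafilter. Both pull back to $\Gal(X)$.
\end{proof}

\begin{corollary}\label{coTree}
Let $T$ be a countable rooted tree and $G=\Aut(T)$. Then $G$ has uncountable strong cofinality iff $\Gal(\emptyset)$ is finite. Moreover, the following are equivalent:
\begin{enumerate}
\item $\Gal(X)$ is finite for every finite $X\subseteq T$;
\item $G$ has the small index property;
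\item $G$ has automatic continuity;
\item $G$ has an open subgroup with ample generics.
\end{enumerate}
\end{corollary}

\begin{proof}
Everything not involving (4) follows from Theorem \ref{Th1}, Proposition \ref{prTree} and Lemma \ref{leSign}. Ample generics imply the small index property \cite[Theorem 6.9]{KR}, so (4) implies (2). The implication from (1) to (4) is essentially Malicki's, and we include a proof for completeness.

Assume (1), so that $G_A$ is open for every closed $A$. Let $C=\ACL(\emptyset)$ and $H=G_C$. A \emph{box over $A$} is a set $\prod_{i\leq n}u_iG_A\subseteq H^n$, where $A$ is closed and $u_iA=A$ for all $i$. We first show that every non-empty open subset of $H^n$ contains boxes over arbitrarily large closed sets.

Index each twin class by an initial segment of $\NN$. An automorphism then amounts to an arbitrary choice of a permutation of the indices of each twin class. Let $u_1,\ldots,u_n\in H$, let $S$ be a finite subtree, and let $\Theta$ be the set of types occurring in $S$. Choose $m$ larger than all indices occurring in $S\cup\bigcup_iu_iS$, and larger than the sizes of the finite twin classes whose members and predecessor have types in $\Theta$. Let $Y\supseteq S$ be the finite set of vertices, of height at most that of $S$, whose path from the root uses only types in $\Theta$ and indices below $m$. On each infinite twin class, change the permutation given by $u_i$ so that it preserves $\{0,\ldots,m-1\}$, without changing it on the indices of vertices of $S$. The new automorphisms agree with the $u_i$ on $S\cup C$ and preserve $Y$. They define a box over $\ACL(Y)$ inside $\prod_i u_iG_S$, as required.

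Now let $U_1,U_2$ be non-empty open subsets of a box over $A$, and choose boxes in them over sets $A_1,A_2\supseteq A$. After conjugating $U_2$ by an element of $G_A$, we may assume that $A_1\cap A_2=A$. The two boxes then meet, by Proposition \ref{prTree}. Thus $G_A$ acts topologically transitively on each box over $A$. In particular $H$ does so on $H^n$, which is a box over $C$.

Finally, we use the following criterion \cite[Proposition 3.2]{BMT}. A topologically transitive continuous action of a Polish group on a Polish space has a comeagre orbit if, for every neighbourhood $V$ of $1$, every non-empty open set contains a non-empty open $U$ such that $VU_1\cap U_2\neq\emptyset$ for all non-empty open $U_1,U_2\subseteq U$. Taking boxes for $U$, we see that $H$ has ample generics.
\end{proof}

Call $T$ \emph{non-degenerate} if every twin class has at least two elements. In that case all but finitely many vertices of $\ACL(X)$ lie in branching orbits, so $\Gal(X)$ is finite iff $\ACL(X)$ is finite. Corollary \ref{coTree} then becomes the main theorem of \cite{Ma1}. Some such assumption is needed for the formulation with $\ACL$, as a single infinite branch shows.

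\section{Rigidity of homogeneous and saturated structures}

Ample generics, and with them the small index property, are known for the random graph \cite{HHLS} and for all free amalgamation structures in a finite relational language \cite{SS}. Two classical structures resisted this approach. Lascar \cite{La2} records that the small index property was unknown for the random tournament. Kwiatkowska and Panagiotopoulos \cite{KP} list the small index property, automatic continuity and the Bergman property as open for both the random tournament and the random poset.

For the poset, the small index property was established in a 2026 preprint of Lupini. We know that preprint only through the account in \cite{St}, and claim no priority for anything it contains.

\begin{corollary}\label{coHom}
Let $M$ be the random tournament, or a countable ultrahomogeneous structure with a stationary independence relation on its finitely generated substructures. Then $\Aut(M)$ has uncountable strong cofinality, the small index property and automatic continuity.
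\end{corollary}

\begin{proof}
Let $\cl(X)$ be the substructure generated by $X$, so that every $\Gal(X)$ is trivial. In the stationary case Theorem \ref{Th1} applies directly.

For the tournament, let $A\perp_C B$ mean $A\cap B\subseteq C$. Axioms (I1)--(I4) are clear. In the situation of (I5), add to $A\cup B$ a disjoint copy of $D\setminus C$. Join it to $A$ as $D\setminus C$ is joined to $A$, and to $B$ as $gD\setminus C$ is joined to $B$. These prescriptions agree on $A\cap B=C$, so they define a finite tournament. Embed it into $M$ over $A\cup B$. Ultrahomogeneity now provides $a$ and $b$.
\end{proof}

The stationary case includes free amalgamation structures in arbitrary countable relational languages. It also includes the random poset, where $A\perp_C B$ means that any comparable $a\in A$ and $b\in B$ have an element of $C$ weakly between them.

Saturated structures show why Theorem \ref{Th1} is stated in terms of the groups $\Gal(X)$. The countable saturated algebraically closed field of characteristic $0$ fails the small index property, because the absolute Galois group of $\mathbb Q$ does. Lascar conjectured that obstructions of this kind are the only ones \cite[Section 4]{La2}: if $M$ is countable and saturated, then every subgroup of index less than $2^{\aleph_0}$ in the group of strong automorphisms contains all strong automorphisms over some finite set. For the theories considered below we take the strong automorphisms over $X$ to be, as is customary, those that fix $\acl(X)$ pointwise.

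Lascar proved the conjecture for almost strongly minimal structures \cite{La1}. The case of structures that are both $\omega$-stable and $\omega$-categorical follows from \cite{HHLS}, and Ghadernezhad \cite{Gh} treated certain ab initio generic structures.

\begin{theorem}\label{ThLas}
Let $M$ be the countable saturated model of a countable complete theory that is either $\omega$-stable, or $\omega$-categorical and simple. Then Theorem \ref{Th1} applies to $M^{\rm eq}$ with $\cl=\acl$. Moreover, for $G^\circ=G_{\acl(\emptyset)}$,
\begin{enumerate}
\item every subgroup of index less than $2^{\aleph_0}$ in $G$, or in $G^\circ$, contains $G_{\acl(X)}$ for some finite $X\subseteq M$;
\item $G^\circ$ has uncountable strong cofinality.
\end{enumerate}
\end{theorem}

\begin{proof}
We work in $M^{\rm eq}$, inside a monster model. A type in finitely many variables over a finite set $X$ has only finitely many extensions to $\acl(X)$. In the $\omega$-stable case their number is bounded by the Morley degree. In the $\omega$-categorical case each sort carries only finitely many $X$-definable equivalence relations. So a type in finitely many variables over a closed set is determined by its restriction to some finite subset, and is therefore realized in $M^{\rm eq}$.

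Elementary maps extend to algebraic closures, so this has two consequences. First, by back-and-forth, every elementary bijection between closed sets extends to an automorphism of $M^{\rm eq}$. Second, the algebraic closure of any finite tuple of the monster model can be moved into $M^{\rm eq}$ over any given closed set. It therefore suffices to verify (I1)--(I5) in the monster model.

Let $\perp$ be non-forking. Both kinds of theories are simple, so (I1)--(I4) are the standard properties of forking \cite{KiPi}. The independence theorem of \cite{KiPi} says the following. If $A\perp_X B$, $d\perp_X A$, $d'\perp_X B$, and $d,d'$ have the same Lascar strong type over $X$, then some $e$ with $e\perp_X AB$ realizes both ${\rm tp}(d/XA)$ and ${\rm tp}(d'/XB)$.

For finite $X$, finite tuples with the same type over $C=\acl(X)$ have the same Lascar strong type over $X$. This is standard for stable theories. In an $\omega$-categorical theory, equality of Lascar strong types over $X$ is an $X$-invariant, hence $X$-definable, bounded equivalence relation. So it has finitely many classes, and they belong to $C$.

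Thus, in the situation of (I5), the types ${\rm tp}(d/A)$ and ${\rm tp}(gd/B)$ have a common extension to $AB$ that does not fork over $C$, for every finite tuple $d$ from $D$. By compactness the same holds for an enumeration of $D$. This is (I5), so Theorem \ref{Th1} applies.

The axioms remain true after naming all elements of $\acl(\emptyset)$, since the automorphisms that they provide fix this set. The automorphism group of the expansion is $G^\circ$, and its group $\Gal(\emptyset)$ is trivial. So (2) follows from Theorem \ref{Th1}(1). Part (1) follows from Theorem \ref{ThSIP}(1), applied to $M^{\rm eq}$ and to the expansion, because every closed set lies in $\acl(X)$ for some finite $X\subseteq M$.
\end{proof}

When the groups $\Gal(X)$ are finite, the abstract group determines its topology. In the $\omega$-categorical case it then determines the structure up to bi-interpretability.

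\begin{corollary}
Let $M$ be as in Corollary \ref{coHom}, or as in Theorem \ref{ThLas} with every $\Gal(X)$ finite. Then $\Aut(M)$ has a unique Polish group topology. If, in addition, $M$ and a countable structure $M'$ are $\omega$-categorical, and $\Aut(M)\cong\Aut(M')$ as abstract groups, then $M$ and $M'$ are bi-interpretable.
\end{corollary}

\begin{proof}
By Theorem \ref{Th1}(3) and the open mapping theorem, every isomorphism of $\Aut(M)$ onto a Polish group is a homeomorphism. Countable $\omega$-categorical structures with topologically isomorphic automorphism groups are bi-interpretable \cite{AZ}.
\end{proof}

\end{document}
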